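# Which designs break the curse of dimensionality in regression?

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study confidence intervals for one coefficient of a linear model with $p\gg n$ controls. Neither the nuisance coefficients nor the precision matrix is sparse, and the design distribution is unknown. We show that the difficulty of this problem is governed by an integer $\ell$, which we call the order of the design. We construct an interval that has finite-sample coverage over all sub-Gaussian designs, and whose length at a design of order $\ell$ is at most a constant times $\min\{1,p^{-1/4}(p/n)^{\ell/2}\}$. For $p\ge n^{1+\delta}$ we prove a matching lower bound whenever the regressor of interest depends on the controls through finitely many unknown directions, under a log-concavity condition. With Gaussian controls of unknown covariance, honest intervals can shrink to a point exactly when $p=o(n^2)$ for a nonlinearly transformed regressor, $p=o(n^{4/3})$ for an unbalanced probit treatment, and $p=o(n^{6/5})$ for a balanced one. Among single-index designs, only the jointly Gaussian one rules out consistent inference at every polynomial growth rate of $p/n$. The lower bound rests on a general theorem about the undetectability of a hidden direction.

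## 1 Introduction

In genetics and in observational studies, a coefficient of interest must often be adjusted for many more controls than there are observations. Each control may matter a little, and the controls may depend on one another in an unknown way. We observe $n$ independent copies of $(y,z,x)\in\mathbb R\times\mathbb R\times\mathbb R^p$ with
$$y=\beta z+x^\top\gamma+\varepsilon,\qquad \mathbb E[\varepsilon\mid z,x]=0,\tag{1}$$
and wish to test $H_0:\beta=\beta_0$ or, equivalently, to form a confidence interval for $\beta$.

Zhu and Bradic (2017) showed that inference is possible if either $\gamma$ or the regression of $z$ on $x$ is sufficiently sparse. This leaves the basic question of what can be done when both are dense. For Gaussian designs the outlook is poor. The optimal rate is already slower than $n^{-1/2}$ when $p/n$ is a constant above one, and its exponent deteriorates as that constant grows (Lu, 2026). We know of no interval that is valid over unknown designs and shrinks at fully dense models when $p\ge n^{1+\delta}$.

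In this article we construct such intervals and determine their optimal length. The answer is
$$\rho_\ell=\min\{1,\;p^{-1/4}(p/n)^{\ell/2}\},\qquad \rho_\infty=1,\tag{2}$$
where the order $\ell$ is the size of the smallest instrument that can be built recursively from moments of the design. Consistent inference is therefore possible exactly when $n\gg p^{1-1/(2\ell)}$.

As an illustration, let $x$ be Gaussian with unknown, well-conditioned covariance. Let $\zeta=\theta^\top x+e$, where $\theta$ is unknown and dense and $e$ is independent Gaussian noise. For $p\ge n^{1+\delta}$ we obtain the following.

| Regressor $z$, centered | Order | Optimal length, capped at 1 | Tends to zero iff |
|---|---|---|---|
| nonlinear increasing function of $\zeta$ | 1 | $p^{1/4}/n^{1/2}$ | $p=o(n^2)$ |
| $1\{\zeta>c\}$, $c\ne0$ | 2 | $p^{3/4}/n$ | $p=o(n^{4/3})$ |
| $1\{\zeta>0\}$ | 3 | $p^{5/4}/n^{3/2}$ | $p=o(n^{6/5})$ |
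| $\zeta$ | $\infty$ | $1$ | never |

One procedure attains all four rates. Its coverage does not depend on any of these descriptions of the design being correct.

### 1.1 Related Work

Cai and Guo (2017) found the minimax length of intervals for sparse $\gamma$. Bradic, Fan and Zhu (2022) allowed dense $\gamma$ and obtained the rate $n^{-1/2}+s\log p/n$ for an $s$-sparse precision row. Without sparsity, Kong and Valiant (2018) estimated the explained variance by path-shaped U-statistics and proved lower bounds for Gaussian designs. Chen, Liu and Mukherjee (2024) used such moments to estimate a coefficient consistently when $p\asymp n$, and Lu (2026) found the optimal rate in that regime. These methods approximate the inverse covariance matrix and make no use of nonlinearity in the design.

Instruments constructed from non-Gaussian regressors go back to Geary (1942); see also Lewbel (1997). Mackey, Syrgkanis and Zadik (2018) and Jin, Mackey and Syrgkanis (2025) exploit a non-Gaussian treatment residual. They require this residual to be independent of $x$, and their bounds require accurate nuisance estimates. We need neither. Our simplest instruments rely on the low rank of inverse regression (Li, 1991), and we allow for their bias in the manner of Conley, Hansen and Rossi (2012).

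Tree-indexed polynomials are familiar from message passing (Bayati, Lelarge and Montanari, 2015). Montanari and Wein (2022) showed them to be optimal among constant-degree polynomials for rank-one matrix estimation. Our lower bound applies to all procedures. It combines the hidden-subspace model of Blanchard et al. (2006) with the cavity method (Talagrand, 2011).

### 1.2 Organization

Section 2 defines the order and the procedure. Section 3 computes the order for two families of designs. Section 4 gives the coverage and optimality theorems, and Section 5 states the general result behind the lower bounds. Proofs are in the appendices.

## 2 Learning with Tree Instruments

We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|_q$ for the $L^q$ norm, and $N$ for an independent standard Gaussian variable or vector.

Fix $M\ge1$ and $\alpha\in(0,1/3)$. Let $\mathcal P$ be the set of laws satisfying (1) with
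$$|\beta|+|\gamma|\le M,\qquad \sup_{|a|=1}\|a^\top(y,z,x)\|_q\le M\sqrt q\quad(q\ge1),\qquad \mathbb E[(z,x)(z,x)^\top]\succeq I/M .$$
The errors may be heteroscedastic. An interval is *honest* if it covers $\beta$ with probability at least $1-\alpha$ under every $P\in\mathcal P$. For $\mathcal Q\subset\mathcal P$, its optimal length is
$$L_n(\mathcal Q)=\inf\Big\{l:\ \text{some honest interval CI has }\inf_{P\in\mathcal Q}P(|\mathrm{CI}|\le l)\ge1-\alpha\Big\}.$$

### 2.1 Challenges

Every square-integrable $f(z,x)$ satisfies
$$\mathbb E[fy]=\beta\,\mathbb E[fz]+\gamma^\top\mathbb E[fx].\tag{3}$$
The usual choice of $f$ is the residual of $z$ on $x$, which cannot be learned here. However, any $f$ with $\mathbb E[fx]=0$ and $\mathbb E[fz]\ne0$ identifies $\beta$. The vector $\mathbb E[fx]$ cannot be estimated either, but its length can be, and its length controls the bias.

Suppose, for example, that $x\sim N(0,\Sigma)$ and that $z$ depends on $x$ through $\theta^\top x$. Every $\mathbb E[h(z)x]$ is then a multiple of $\Sigma\theta$, so a combination of two functions $h$ is uncorrelated with $x$. For Gaussian or binary $z$ this combination is also uncorrelated with $z$. Richer functions are then needed.

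### 2.2 From a parametric null to tree moments

Let $\mathcal H=\{\cos(sz),\sin(sz):s\in\mathbb Q\}$. A *tree* $T$ is a finite rooted tree with a function from $\mathcal H$ at each vertex, and $|T|$ is its number of vertices. If the root carries $h$ and has subtrees $T_1,\dots,T_k$, where $k\ge0$, define
$$f_T(z,x)=h(z)\prod_{j=1}^k x^\top\mu_{T_j},\qquad \mu_T=\mathbb E[f_T(z,x)\,x].$$

**Definition.** An *instrument of order $\ell$* is a finite combination $f=\sum_{|T|\le\ell}c_Tf_T$ with $\mathbb E[fx]=0$ and $\mathbb E[fz]=1$. The *order of the design* is the least $\ell$ for which one exists.

The functions $f_T$ are unknown. Nevertheless, the numbers
$$A_T=\mathbb E[f_Ty],\qquad B_T=\mathbb E[f_Tz],\qquad \Gamma_{TT'}=\mu_T^\top\mu_{T'}$$
have unbiased estimators. Fix a finite set $\mathcal T$ of trees.

**Step 1.** For a tree with vertex weights $h_v$, consider the average of
$$\prod_v h_v(y_{i_v},z_{i_v})\prod_{\text{edges }uv}x_{i_u}^\top x_{i_v}\tag{4}$$
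over all assignments of distinct observations $i_v$ to the vertices. Multiplying the root weight of $T$ by $y$ or by $z$ gives $\hat A_T$ or $\hat B_T$. Joining the roots of $T$ and $T'$ by an edge gives $\hat\Gamma_{TT'}$.

**Step 2.** Put $\lambda_T=C_*p^{-1/4}(p/n)^{|T|/2}$ and $\lambda(c)=\sum_T|c_T|\lambda_T$. Report
$$\mathrm{CI}=\Big\{b\in[-M,M]:\ |c^\top(\hat A-b\hat B)|\le M(c^\top\hat\Gamma c)_+^{1/2}+(M+1)\lambda(c)\ \text{ for all }c\in\mathbb R^{\mathcal T}\Big\}.$$
This set is an intersection of intervals. We reject $H_0$ when $\beta_0\notin\mathrm{CI}$.

## 3 Advancements beyond Gaussian designs

### 3.1 Designs of finite rank

Let $F$ be a centered sub-Gaussian law of $(z,w)\in\mathbb R\times\mathbb R^r$ with nonsingular covariance. Let $\mathcal Q(F)$ consist of those $P\in\mathcal P$ under which
$$x=O(w,g),\qquad (z,w)\sim F,$$
for an unknown orthogonal matrix $O$ and a centered vector $g$ independent of $(z,w)$. The law of $g$ is unknown. Write $\ell(F)$ for the order of the design $(z,w)$.

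**Proposition 1.** *Every design in $\mathcal Q(F)$ has order $\ell(F)$, and $\ell(F)\le r+1$. If $F$ is Gaussian and the regression coefficient of $z$ on $w$ has nonzero components in exactly $k$ eigenspaces of $\mathrm{Cov}(w)$, then $\ell(F)=k+1$.*

### 3.2 Single-index designs with unknown covariance

Now let $r=1$ and $w\sim N(0,1)$. Let $\mathcal S(F)$ consist of those $P\in\mathcal P$ under which, for some unknown $\Sigma$ and $\theta$,
$$x\sim N(0,\Sigma),\qquad (z,\theta^\top x)\sim F,\qquad z\text{ is independent of }x\text{ given }\theta^\top x .$$
Let $\ell^*(F)$ be the least $k\ge1$ for which there are no $a\ne0$ and $\sigma\ge0$ with
$$\mathbb E[w^j\mid z]=\mathbb E[(az+\sigma N)^j\mid z],\qquad j=1,\dots,k.\tag{5}$$

**Proposition 2.** *$\ell^*(F)=\infty$ if and only if $(z,w)$ is jointly Gaussian and correlated. For $\zeta=w+e$, with $e$ an independent nondegenerate centered Gaussian variable, $\ell^*(F)$ takes the values in the table of Section 1. In the first row the function is assumed strictly increasing and Lipschitz.*

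## 4 Asymptotic properties

### 4.1 Size properties

**Theorem 1.** *Let $p\ge n\ge2\max_{T\in\mathcal T}|T|$. There is $C_*=C_*(\mathcal T,M,\alpha)$ such that under every $P\in\mathcal P$, with probability at least $1-\alpha$, we have $\beta\in\mathrm{CI}$ and*
$$|\mathrm{CI}|\le4(M+1)\inf\Big\{|\mathbb E[fx]|+\lambda(c):\ f=\textstyle\sum_{T\in\mathcal T}c_Tf_T,\ \mathbb E[fz]=1\Big\}.$$

**Remark 1.** The bound covers approximate instruments as well as exact ones, and the order need not be known. Take finite sets $\mathcal T_j$ increasing to the set of all trees. Intersect the resulting intervals at levels $\alpha2^{-j}$, over those $j\le n$ for which the theorem applies. This single interval is honest and attains every upper bound below for large $n$.

### 4.2 Minimax testing

A density $e^{-V}$ is *strongly log-concave with constant $c>0$* if $V(w)-c|w|^2/2$ is convex. The value $V=\infty$ is allowed.

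**Condition 1.** *Under $F$, the law of $w$ given $z$ has a strongly log-concave density, with a constant that does not depend on $z$.*

This holds whenever $w$ is Gaussian and the likelihood of $z$ is log-concave in $w$. Probit, logit and their ordered versions are examples.

**Theorem 2.** *Let $F$ be as in Section 3.1 and satisfy Condition 1. Let $\delta\in(0,1]$ and $p\ge n^{1+\delta}$. If $M\ge M_0(F,\delta)$, then for all large $n$,*
$$c\,\rho_{\ell(F)}\le L_n(\mathcal Q(F))\le C\rho_{\ell(F)},$$
*where $c,C>0$ do not depend on $n$ or $p$.*

**Theorem 3.** *Let $F$ be as in Section 3.2. Under the same conditions,*
$$c\,\rho_{\ell^*(F)}\le L_n(\mathcal S(F))\le C\rho_{\ell^*(F)}.$$

**Remark 2.** The upper bounds need only $p\ge n$ and do not use Condition 1. Hence every non-Gaussian $F$ of Section 3.2 allows consistent honest inference for some polynomial growth of $p/n$. The lower bound $c\rho_1$ also holds without Condition 1. Thus none of these families allows root-$n$ honest intervals when $p\ge n^{1+\delta}$, or shrinking ones when $p\gtrsim n^2$.

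**Remark 3.** The lower bounds use only well-conditioned designs and independent Gaussian errors. They show that no test of $H_0$ that is valid over $\mathcal P$ can have uniformly high power against alternatives in these families at distance $c\rho_\ell$.

## 5 Hidden Directions in High Dimensions

When $p\ll n^2$, both hypotheses in our lower bound are easily distinguished from pure noise. A second-moment comparison with noise is therefore uninformative. We use instead the following result, which does not refer to regression.

Let $n^{1+\delta}\le p\le n^2$, and put
$$m=\lfloor p/3\rfloor,\qquad\kappa=\sqrt{n/p},\qquad\tau=\tau_0p^{-1/4},$$
where $\tau_0\in(0,1]$ is fixed. Let $t$ be an observed label and $\omega=(\omega_0,\dots,\omega_r)$ a hidden vector, with $r$ fixed. Their law may depend on $n$.

Let $U^0\in\mathbb R^{m\times1}$ and $U^1\in\mathbb R^{m\times r}$ be independent, uniformly distributed orthonormal frames, and let $U=\mathrm{diag}(U^0,U^1)$. Given $U$, draw $n$ independent copies of $(t,x)$, where
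$$x=(x^0,x^1)=U\omega+(I-UU^\top)N\in\mathbb R^{2m}.$$
Let $\mathbb P_1$ be the law of the sample, with $U$ integrated out. Let $\mathbb P_0$ be its law after every $x^0$ is replaced by independent standard Gaussian noise.

Assign *levels* $d_1,\dots,d_r\in\{1,2,\dots,\infty\}$. For a possibly empty tuple $J$ of indices, write $\omega_J=\prod_{j\in J}\omega_j$ and $d_J=\sum_{j\in J}d_j$. Set $\kappa^\infty=0$.

**Condition 2.** *For all large $n$, all $q$, and all tuples $J$ from $\{1,\dots,r\}$, the following hold with constants independent of $n$ and $\tau_0$.*

*(a) $\omega$ is sub-Gaussian, and its law given $t$ has a strongly log-concave density, uniformly in $t$.*

*(b) $\mathbb E[\omega_j\omega_J\mid t]=0$ whenever $j\ge1$ and $d_J<d_j-1$.*

*(c) $\kappa^{d_J+1}\,\|\mathbb E[\omega_0\omega_J\mid t]\|_q\le C_{q,J}\,\tau$.*

**Theorem 4.** *Under Condition 2, $\limsup_n\mathrm{TV}(\mathbb P_0,\mathbb P_1)\le C\tau_0^2$, where $C$ does not depend on $\tau_0$.*

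The proof shows that a direction of level $d$ has posterior mean of length $O(\kappa^d+\tau)$. The direction $U^0$ has posterior mean of length $O(\tau)$, which is too small for it to be detected.

## Discussion

Sparsity of the design is one way to make a dense model testable. Nonlinearity of the design is another, and Theorems 2 and 3 give its exact value, with a sequence of thresholds $p\asymp n^{2\ell/(2\ell-1)}$.

The results have limits. The instruments rely on the conditional mean in (1) being linear, so they do not apply to a projection coefficient in a misspecified model. The procedure uses the bound $M$, and its constants are conservative. We have not proved the lower bound for $\ell\ge2$ without Condition 1, or for general designs of unbounded rank. Nor do we claim optimality when $p=n^{1+o(1)}$.

## A Proofs of the main results

We use two elementary facts.

**(F1)** If $V$ is integrable and $\mathbb E[Vh(z)]=0$ for all $h\in\mathcal H$, then $\mathbb E[V\mid z]=0$. This follows from continuity and uniqueness of Fourier transforms.

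**(F2)** We have $\ell(F)\ge\ell$ if and only if some $u=z-\theta_0^\top w$ satisfies $\mathbb E[uf_T]=0$ for all $|T|<\ell$. Indeed, a linear functional vanishes on the common kernel of finitely many others exactly when it is a combination of them.

*Proof of Theorem 1.* By Lemma 1 of Appendix B.2 and Chebyshev's inequality, for large $C_*$ the bounds
$$|\hat\Gamma_{TT'}-\Gamma_{TT'}|\le\lambda_T\lambda_{T'},\qquad|\hat A_T-A_T|+M|\hat B_T-B_T|\le\lambda_T$$
hold for all $T,T'\in\mathcal T$ with probability at least $1-\alpha$. Work on this event, and let $f=\sum c_Tf_T$. Since $c^\top\Gamma c=|\mathbb E[fx]|^2$,
$$\big|(c^\top\hat\Gamma c)_+^{1/2}-|\mathbb E[fx]|\big|\le\lambda(c).$$
By (3), $|c^\top(\hat A-\beta\hat B)|\le M|\mathbb E[fx]|+\lambda(c)$. Hence $\beta\in\mathrm{CI}$.

If $b\in\mathrm{CI}$ and $\mathbb E[fz]=1$, then
$$|\beta-b|=\big|c^\top(A-bB)-\gamma^\top\mathbb E[fx]\big|\le2M|\mathbb E[fx]|+2(M+1)\lambda(c).\qquad\square$$

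*Proof of Theorem 2.* Write $\ell=\ell(F)$. By the proof of Proposition 1, one set of coefficients $c_T$ gives an instrument of order $\ell$ throughout $\mathcal Q(F)$. Theorem 1 and $|\mathrm{CI}|\le2M$ give the upper bound.

For the lower bound we may assume $p\le n^2$. For larger $p$, pad the construction for $p=n^2$ with independent standard Gaussian coordinates; $\rho_\ell=1$ in both cases.

**Step 1: levels.** Let $\mathcal V_k=\mathrm{span}\{\mu_T:|T|\le k\}\subset\mathbb R^r$. Rotate $w$ so that each $\mathcal V_k$ is spanned by coordinate vectors, and put $d_j=\min\{k:e_j\in\mathcal V_k\}$. Then $e_j\perp\mathcal V_k$ for $k<d_j$.

If $d_J<\infty$, the function $h(z)w_J$ is a combination of $f_T$ with $|T|\le d_J+1$. With $u$ from (F2), fact (F1) gives
$$\mathbb E[w_jw_J\mid z]=0\ \text{ if }d_J<d_j-1,\qquad\mathbb E[uw_J\mid z]=0\ \text{ if }d_J<\ell-1.\tag{6}$$

**Step 2: two hypotheses.** Let $R=\lceil2/\delta\rceil$, so that $\kappa^R\le p^{-1/2}$. Let $\xi_0,\dots,\xi_{R+1}$ be independent standard Gaussian variables, independent of $(z,w)$. Set
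$$y=\xi_0,\qquad\eta_k=\xi_{k-1}+\xi_k,\qquad\Delta=\tau_0\rho_\ell .$$
Apply the construction of Section 5 with
$$t=(y,z),\qquad\omega_0=\Delta u+\eta_{R+1},\qquad(\omega_j)_{j\ge1}=(w,\eta_1,\dots,\eta_R),$$
giving $\eta_k$ the level $k$. Fill the remaining $p-2m$ coordinates of $x$ with independent standard Gaussian noise.

Under $\mathbb P_0$, given $U$, regress $y$ on $\eta_1,\dots,\eta_R$. The residual is Gaussian and independent of $(z,x)$, so (1) holds with $\beta=0$.

Under $\mathbb P_1$, given $U$, regress $y$ on $\eta_1,\dots,\eta_{R+1}$. The residual is $(R+2)^{-1}\sum_{k=0}^{R+1}(-1)^k\xi_k$, which is independent of $(z,x)$. Comparing coefficients of $\xi_{R+1}$ shows that $\eta_{R+1}$ has regression coefficient $(-1)^R/(R+2)$. Since
$$\eta_{R+1}=\omega_0-\Delta z+\Delta\theta_0^\top w,$$
model (1) holds with a coefficient $\beta_1$ that does not depend on $U$, and $|\beta_1|=\Delta/(R+2)$.

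The changes of variables above, and their inverses, are bounded uniformly in $\Delta\le1$. For large $M$, therefore, $\mathbb P_1$ is a mixture over $\mathcal P$. Likewise $\mathbb P_0$ is a mixture over members of $\mathcal Q(F)$ in which $g$ is Gaussian.

**Step 3: Condition 2.** Given $t$, the vector $\omega$ is a uniformly well-conditioned affine image of $(w,\xi_1,\dots,\xi_{R+1})$. This gives (a).

Conditional moments given $t$ factor into a part in $(z,w)$ and a part in $(y,\eta)$. If $d_J<k-1$, then $\eta_k$ is centered and independent of $(t,\omega_J)$. Together with (6), this gives (b). It also bounds the left side of (c) by a constant times $\Delta\kappa^\ell+\kappa^{R+1}$, which is at most $2\tau$ for large $n$.

**Step 4: conclusion.** By Theorem 4 we can fix $\tau_0$ so that $\mathrm{TV}(\mathbb P_0,\mathbb P_1)<1-3\alpha$ for large $n$. Suppose an honest interval has length at most $l$ with probability at least $1-\alpha$ on $\mathcal Q(F)$. Then with positive $\mathbb P_0$-probability it has length at most $l$ and contains both $0$ and $\beta_1$. Hence $l\ge\tau_0\rho_\ell/(R+2)$.

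For the bound $c\rho_1$ in Remark 2, take $u=z$ and $\Delta=\tau_0\rho_1$. Move $w$ from $\omega$ to the label $t$, and store it in $r$ of the remaining coordinates of $x$. Condition 1 is then not needed. $\square$

*Proof of Theorem 3.* **Upper bound.** We may assume $\ell^*=\ell^*(F)<\infty$. Consider the space spanned by $h(z)w^j$ with $h\in\mathcal H$ and $j<\ell^*$. We claim that it contains a function $Q$ with
$$\mathbb E[Qw]=0,\qquad\mathbb E[\partial_wQ]=0,\qquad\mathbb E[Qz]=1.$$

Otherwise $\mathbb E[Qz]=c_1\mathbb E[Qw]+c_2\mathbb E[\partial_wQ]$ on the whole space. By (F1), the case $j=0$ gives $c_1\neq0$ and $\mathbb E[w\mid z]=az$ with $a=1/c_1$. The other cases give
$$\mathbb E[w^j(w-az)\mid z]=-ac_2\,j\,\mathbb E[w^{j-1}\mid z],\qquad1\le j<\ell^*.$$
If $\ell^*\ge2$, the case $j=1$ shows that $-ac_2=\mathrm{Var}(w\mid z)\ge0$. The display is the recursion for Gaussian moments. So (5) holds with $k=\ell^*$, a contradiction.

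Write $x=\mu w+g$, where $\mu=\Sigma\theta$ and $g$ is centered Gaussian and independent of $(z,w)$. Note that $|\mu|^2\ge1/M$. Then
$$s:=\mu^\top x/|\mu|^2=w+g',$$
where $g'\sim N(0,v^2)$ and $v$ is bounded.

Obtain $f$ from $Q$ by replacing each $w^j$ with the Hermite polynomial $\mathbb E_N(s+\mathrm ivN)^j$. Then $\mathbb E[f\mid z,w]=Q$ and $\mathbb E[\partial_sf\mid z,w]=\partial_wQ$. Hence $\mathbb E[fz]=1$, and Gaussian integration by parts gives
$$\mathbb E[fx]=\mu\,\mathbb E[Qw]+\mathrm{Cov}(g,g')\,\mathbb E[\partial_wQ]=0.$$

If $\ell^*=1$, then $f$ is a combination of one-vertex trees. If $\ell^*\ge2$, some $h_0\in\mathcal H$ has $\mathbb E[h_0(z)w]\ne0$. The function $h(z)(\mu^\top x)^j$ is then a fixed multiple of $f_T$, where $T$ is the star with root $h$ and $j$ leaves $h_0$. In both cases $f$ is an instrument of order $\ell^*$, with a fixed set of trees and with coefficients bounded over $\mathcal S(F)$. Theorem 1 applies.

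**Lower bound.** Fix a finite $L\le\ell^*$. We construct a finite-rank design $F_L$ with $\ell(F_L)\ge L$. Take $F_1=F$. For $L\ge2$, take independent standard Gaussian variables $g_1,\dots,g_{L-1}$, put $g_0=w$, and let $F_L$ be the law of $(z,\tilde w)$, where
$$\tilde w_k=g_{k-1}+g_k\quad(1\le k<L),\qquad\tilde w_L=g_{L-1}.$$
The vector $\tilde w$ is Gaussian and is an invertible linear image of $(w,g_1,\dots,g_{L-1})$. So $F_L$ satisfies Condition 1.

If $|T|\le k<L$, then $f_T$ is a polynomial of degree less than $k$ in $\tilde w_1,\dots,\tilde w_{k-1}$, with coefficients depending on $z$, and $\mu_T\in\mathrm{span}(e_1,\dots,e_k)$. This follows by induction on $k$, since each $\tilde w_j$ with $j>k$ is centered and independent of $(z,g_0,\dots,g_{k-1})$.

Let $a,\sigma$ satisfy (5) with $k=L-1$, and put
$$u=w-az+\sigma^2\sum_{k=1}^{L-1}(-1)^kg_k .$$
For $|T|<L$, the expectation $\mathbb E[uf_T\mid z]$ involves only the first $L-1$ conditional moments of $w$. We may therefore compute it as if $w\mid z\sim N(az,\sigma^2)$. In that case, given $z$, the variable $u$ is centered, and it is jointly Gaussian and uncorrelated with $\tilde w_1,\dots,\tilde w_{L-1}$. Thus $\mathbb E[uf_T]=0$. Applying (F2) to $-u/a$ gives $\ell(F_L)\ge L$.

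The null laws constructed for $F_L$ in Theorem 2 have Gaussian $x$ and belong to $\mathcal S(F)$. Hence $L_n(\mathcal S(F))\ge c\rho_L$. Take $L=\ell^*$ if it is finite. Otherwise take $L\ge1/\delta$, for which $\rho_L=1$. $\square$

## B Proofs of the remaining results

### B.1 Proof of Theorem 4

Put $\Lambda=\log n$. A quantity is *negligible* if it is $O(n^{-A})$ for every $A$. The symbol $\lesssim$ denotes an inequality for large $n$, up to a constant that may depend on $q$ but not on $n$ or $\tau_0$. We take $q\ge2$, and write $\phi$ for the standard Gaussian measure or density.

We use five standard facts.

1. The first $\nu$ rows $Z$ of a uniform $m\times r$ frame have density proportional to $\det(I-Z^\top Z)^{(m-\nu-r-1)/2}$ on $\{Z^\top Z\prec I\}$, if $\nu+r\le m$ (Eaton, 1989).
2. The singular values of a standard Gaussian $\nu\times m$ matrix, $\nu\le m$, lie within $\sqrt\nu+s$ of $\sqrt m$ with probability at least $1-2e^{-s^2/2}$ (Davidson and Szarek, 2001).
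3. A strongly log-concave law with constant $c$ has covariance at most $I/c$ (Brascamp and Lieb, 1976).
4. The Hermite tensors $H_k(x)=\mathbb E_N(x+\mathrm iN)^{\otimes k}$ satisfy $\|\langle\Theta,H_k\rangle\|_{L^q(\phi)}\le q^{k/2}\sqrt{k!}\,|\Theta|$, by hypercontractivity (Janson, 1997).
5. Let $\mathsf H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. If two joint laws have successive conditional laws $P_i$ and $Q_i$, then $\mathsf H^2(P,Q)\le C\sum_i\mathbb E_P\mathsf H^2(P_i,Q_i)$ for an absolute constant $C$ (Jayram, 2009; Foster et al., 2024).

**Step 1: truncation.** Condition the law of $(t,\omega)$ on $|\omega|\le\Lambda$. This changes $\mathbb P_0$ and $\mathbb P_1$ negligibly in total variation and preserves strong log-concavity.

For a polynomial $\psi$, it changes $\mathbb E[\psi(\omega)\mid t]$ by at most
$$\mathbb E\Big[\big(|\psi(\omega)|+\sup_{|\omega'|\le\Lambda}|\psi(\omega')|\big)1\{|\omega|>\Lambda\}\,\Big|\,t\Big],$$
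which is negligible in every $L^q$. We may thus assume $|\omega|\le\Lambda$, with (b) and (c) holding up to negligible errors.

**Step 2: the posterior of $U$.** Let $\mathcal D_\nu$ be the first $\nu\le n$ observations under $\mathbb P_1$, and let $\bar U_\nu=\mathbb E[U\mid\mathcal D_\nu]$. For $b\in\{0,1\}$, let $X^b$ be the $\nu\times m$ data matrix of block $b$, and put
$$K^b=X^bX^{b\top},\qquad W^b=X^bU^b,\qquad r_0=1,\quad r_1=r.$$
The rows of $W=(W^0,W^1)$ are the hidden vectors.

The matrix $K^b$ is $W^bW^{b\top}$ plus a standard Wishart matrix with $m-r_b$ degrees of freedom. By fact 2, the event $\mathcal G_\nu$ that $\|K^b/m-I\|_{\rm op}\le n^{-\delta/4}$ for both blocks fails with negligible probability.

Projecting onto the row space and the kernel of $X^b$, write
$$U^b=S^b+V^bD^b,\qquad S^b=X^{b\top}(K^b)^{-1}W^b,\qquad D^b=(I-S^{b\top}S^b)^{1/2}.$$
Let $S,V,D$ be the corresponding block-diagonal matrices.

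The likelihood of $U$ is $\prod_i\varphi(U^\top x_i\mid t_i)/\phi(U^\top x_i)$, where $\varphi(\cdot\mid t)$ is the conditional density of $\omega$. It depends on $U$ only through $W$. Under the posterior, therefore, $V^0$ and $V^1$ are independent uniform frames in the kernels, independent of $W$. In particular $\bar U_\nu=\mathbb E[S\mid\mathcal D_\nu]$.

By fact 1, the posterior density of $W$ is proportional to
$$e^{|W|^2/2}\prod_i\varphi(W_i\mid t_i)\prod_b\det\big(I-W^{b\top}(K^b)^{-1}W^b\big)^{(m-\nu-r_b-1)/2}.$$
The function
$$-\log\det(I-Z^\top Z)-|Z|^2=\sum_{k\ge2}\mathrm{tr}\big((Z^\top Z)^k\big)/k$$
is convex, being a sum of powers of Schatten norms. On $\mathcal G_\nu$, the determinants therefore contribute curvature at least $1-o(1)$, which offsets the factor $e^{|W|^2/2}$. By (a), the posterior of $W$ is strongly log-concave with a fixed constant.

Using fact 3 and $|W|^2\le n\Lambda^2$, we obtain on $\mathcal G_\nu$, for every matrix $\Theta$,
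$$\mathrm{Var}(\langle\Theta,S\rangle\mid\mathcal D_\nu)\lesssim|\Theta|^2/p,\qquad|S|\le s_*:=C\Lambda\kappa.\tag{7}$$
The formula for $S$ also gives $|\bar U_\nu e_j|^2\lesssim p^{-1}\sum_{i\le\nu}\mathbb E[W_{ij}\mid\mathcal D_\nu]^2$ on $\mathcal G_\nu$. By exchangeability and Minkowski's inequality, up to a negligible term,
$$\big\||\bar U_\nu e_j|\big\|_q\lesssim\kappa\,\big\|\mathbb E[W_{\nu j}\mid\mathcal D_\nu]\big\|_q.\tag{8}$$

**Step 3: the law of a new observation.** Fix $\mathcal D_{\nu-1}\in\mathcal G_{\nu-1}$. Let $\mathbb E'$ denote posterior expectation, and write $\bar U=\bar U_{\nu-1}$.

Let $\pi(x\mid\omega)$ be the density, relative to $\phi$, of the next $x$ given its hidden vector. By Bayes' rule, it equals the posterior density of $U^\top x$ at $\omega$, divided by $\phi(\omega)$.

Let $\pi_S(x\mid\omega)$ be the $N(S^\top x,I-S^\top S)$ density at $\omega$, divided by $\phi(\omega)$. Mehler's formula reads
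$$\pi_S(x\mid\omega)=\sum_{k\ge0}\frac1{k!}\big\langle S^{\otimes k}H_k(\omega),H_k(x)\big\rangle.\tag{10}$$
Since $|H_k(\omega)|\le\mathbb E(\Lambda+|N|)^k\le(C\Lambda)^k\sqrt{k!}$, fact 4 bounds the $k$th term by $(C_q\Lambda|S|)^k$ in $L^q(\phi)$. This is at most $n^{-k\delta/4}$ when $|S|\le s_*$.

We claim that
$$\sup_{|\omega|\le\Lambda}\|\pi(\cdot\mid\omega)-\pi_{\bar U}(\cdot\mid\omega)\|_{L^q(\phi)}\lesssim\Lambda^4p^{-1/2}.\tag{11}$$

We first integrate out $V$. Let $m'=m-\nu+1$, and let $\chi_b$ be the squared length of the projection of $x^b$ on the kernel of $X^b$. Under $\phi$ it is $\chi^2_{m'}$. Given $x$, the density of $V^{b\top}x^b$ at $v$ is
$$(2\pi)^{-r_b/2}(m'/\chi_b)^{r_b/2}\,(1-|v|^2/\chi_b)_+^{(m'-r_b-2)/2}\,\{1+O(1/p)\}.$$
If $|\chi_b-m'|\le\Lambda^2\sqrt{m'}$ and $|v|\le3\Lambda$, this equals $\phi(v)\{1+O(\Lambda^4p^{-1/2})\}$.

We evaluate these densities at the blocks of $D^{-1}(\omega-S^\top x)$, which has length at most $3\Lambda$ when $|S^\top x|\le1$. For fixed $S$, the conditions on $\chi_b$ and $S^\top x$ fail with $\phi$-probability at most $Ce^{-c\Lambda^4}$. On the exceptional set, both density ratios are at most $Ce^{\Lambda^2/2}\{1+\prod_b(m'/\chi_b)^{r_b/2}\}$. The last factor has bounded moments, so this set contributes negligibly. Hence
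$$\|\pi-\mathbb E'\pi_S\|_{L^q(\phi)}\lesssim\Lambda^4p^{-1/2}.$$

We next integrate out $S$. By (10) and fact 4,
$$\|\mathbb E'\pi_S-\pi_{\bar U}\|_{L^q(\phi)}\le\sum_{k\ge2}(C_q\Lambda)^k\,|\mathbb E'S^{\otimes k}-\bar U^{\otimes k}|.$$
With $S'$ an independent posterior copy,
$$|\mathbb E'S^{\otimes k}-\bar U^{\otimes k}|^2=\mathbb E'\big[\langle S,S'\rangle^k-2\langle S,\bar U\rangle^k+|\bar U|^{2k}\big].$$
Both inner products have mean $|\bar U|^2$. By (7), they are bounded by $s_*^2$ and have variance $O(1/p)$. Expand the powers to second order about $|\bar U|^2$. The constant terms cancel and the linear terms have mean zero, leaving $O(k^2s_*^{2k-4}/p)$. The sum over $k$ is then $O(\Lambda^2p^{-1/2})$, which proves (11).

**Step 4: one-step bounds.** For the new observation $(t,x)$, put
$$G=\mathbb E[\pi(x\mid\omega)\mid t],\qquad G_j=\mathbb E[\omega_j\pi(x\mid\omega)\mid t],$$
where only $\omega$ is integrated. Given $t$ and $\mathcal D_{\nu-1}$, the density of $x$ is $G$, and $\mathbb E[W_{\nu j}\mid\mathcal D_\nu]=G_j/G$.

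By (10) and (11), $\|G-1\|_{L^q(\phi)}\lesssim n^{-\delta/4}$ for every $q$. So $\phi(G<1/2)$ is negligible.

Let $s_j=|\bar Ue_j|$ and $s_J=\prod_{j\in J}s_j$. With $k_0=\lceil8/\delta\rceil$, define
$$\Phi_j=\sum_{J}\big|\mathbb E[\omega_j\omega_J\mid t]\big|\,s_J,$$
where $J$ ranges over tuples from $\{0,\dots,r\}$ of length at most $k_0$.

The terms $k>k_0$ in (10) sum to $O(1/p)$ in $L^q(\phi)$. For $k\le k_0$, expand
$$\bar U^{\otimes k}H_k(\omega)=\mathbb E_N(\bar U\omega+\mathrm i\bar UN)^{\otimes k}$$
into monomials $\omega_J$. The coefficient of $\omega_J$ is a tensor of norm $O(s_J)$. By fact 4 and (11),
$$\|G_j\|_{L^q(\phi)}\lesssim\Phi_j+\Lambda^5p^{-1/2}.$$
Since $|G_j/G|\le\Lambda$, the events $\{G<1/2\}$ and $\mathcal G_{\nu-1}^c$ contribute negligibly. With (8) we obtain
$$\big\||\bar U_\nu e_j|\big\|_q\lesssim\kappa\|\Phi_j\|_q+\Lambda^5p^{-1/2}.\tag{12}$$

Now let $\bar G=\int G\,\phi(dx^0)$. The density $\pi_{\bar U}$ factors over the two blocks. By (10), its factor for block $0$ is $1+\omega_0\,x^{0\top}\bar U^0$ plus a remainder of $L^2(\phi)$ norm $O(\Lambda^2s_0^2)$. Expanding the factor for block $1$ as above gives
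$$\|G-\bar G\|_{L^2(\phi)}\lesssim s_0\Phi_0+\Lambda^2s_0^2+\Lambda^5p^{-1/2}.\tag{13}$$

**Step 5: induction.** Set $d_0=\infty$. We show that for each fixed $i\ge0$, all $j$ and all $q$,
$$\max_{\nu\le n}\big\||\bar U_\nu e_j|\big\|_q\lesssim\kappa^{d_j}+\kappa^i+\tau.\tag{14}$$
This is trivial for $i=0$. Suppose it holds for $i$. Hölder's inequality gives $\|s_J\|_q\lesssim\kappa^{d_J}+\kappa^i+\tau$. The new label $t$ is independent of $\bar U$, so
$$\|\Phi_j\|_q\lesssim\sum_J\kappa^{d_J}\|\mathbb E[\omega_j\omega_J\mid t]\|_q+\kappa^i+\tau\lesssim\kappa^{d_j-1}+\kappa^i+\tau/\kappa.\tag{15}$$
In the last step, tuples containing $0$ have $\kappa^{d_J}=0$. For the other tuples we used (b) when $j\ge1$ and (c) when $j=0$.

Substitute (15) into (12). Since $\Lambda^5p^{-1/2}\le\tau$ for large $n$, and $\bar U_0=0$, we obtain (14) for $i+1$.

Taking $i=\lceil2/\delta\rceil$, so that $\kappa^i\le\tau$ for large $n$, we conclude that
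$$\|s_0\|_4\lesssim\tau,\qquad\|\Phi_0\|_4\lesssim\tau/\kappa.$$

**Step 6: conclusion.** Apply fact 5, revealing first all labels and all $x_i^1$, whose law is the same under $\mathbb P_0$ and $\mathbb P_1$, and then $x_1^0,\dots,x_n^0$ in turn.

By convexity of $\mathsf H^2(\cdot,\phi)$, the term for $x_i^0$ can only increase if we condition on all the other data. By exchangeability, with $\nu=n$,
$$\mathsf H^2(\mathbb P_1,\mathbb P_0)\lesssim n\,\mathbb E\int\big(\sqrt G-\sqrt{\bar G}\big)^2d\phi.$$
The integrand is at most $2(G-\bar G)^2$ where $G\ge1/2$. It is at most $|G-\bar G|$ on the negligible set where $G<1/2$. The event $\mathcal G_{n-1}^c$ is also negligible. By (13),
$$\mathsf H^2(\mathbb P_1,\mathbb P_0)\lesssim n\big(\tau^4/\kappa^2+\Lambda^4\tau^4+\Lambda^{10}/p\big)=\tau_0^4+o(1).$$
Since $\mathrm{TV}\le\mathsf H$, the theorem follows. $\square$

### B.2 Auxiliary materials

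**Lemma 1.** *Let a tree have $k\le n\le p$ vertices, with weights bounded by $1+|y|+|z|$. Under every $P\in\mathcal P$, the average of (4) has variance at most $C(k,M)\,p^{k-1}/n^k$.*

*Proof.* For a nonempty vertex set $E$, let $\Psi_E$ be the conditional expectation of (4) given the observations at $E$. Root the tree at a vertex $o\in E$.

Working up from the leaves, define for $v\ne o$
$$M_v=h_vx_v\prod_{c\text{ child of }v}x_v^\top M_c\qquad\text{if }v\in E.$$
If $v\notin E$, let $M_v$ be the expectation of this expression over the observation at $v$.

The vectors $M_c$ are independent of one another and of the observation at $v$. Hölder's inequality and the sub-Gaussian bound give
$$\mathbb E|M_v|^2\le Cp\prod_c\mathbb E|M_c|^2\quad(v\in E),\qquad|M_v|\le C\prod_c|M_c|\quad(v\notin E).$$
Since $\Psi_E=h_o\prod_cx_o^\top M_c$, we get $\mathbb E\Psi_E^2\le Cp^{|E|-1}$.

Two terms of the average that share exactly $s\ge1$ observations thus have covariance at most $Cp^{s-1}$. Such pairs form a fraction at most $Cn^{-s}$ of all pairs. Summing over $s\le k$ and using $p\ge n$ completes the proof. $\square$

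*Proof of Proposition 1.* By induction on $|T|$, each $f_T$ equals the corresponding function of $(z,w)$ under $F$, and $\mathbb E[f_Tg]=0$. So the instruments are the same throughout $\mathcal Q(F)$.

Let $\Sigma=\mathrm{Cov}(w)$ and $\theta=\Sigma^{-1}\mathbb E[zw]$. With $\mathcal V_k$ as in the proof of Theorem 2 and $\mathcal V_0=\{0\}$, fact (F1) gives $\Sigma\theta\in\mathcal V_1$. Also $\Sigma\mathcal V_k\subset\mathcal V_{k+1}$. If $\theta$ meets exactly $k\le r$ eigenspaces, then
$$\theta\in\mathrm{span}(\Sigma\theta,\dots,\Sigma^k\theta)\subset\mathcal V_k.$$
Suppose $\ell(F)\ge k+2$. The variable $u$ of (F2) is then orthogonal to $z$, by (F1), and to $\theta^\top w$. But $\mathbb E[u(z-\theta^\top w)]=\mathbb E(z-\theta^\top w)^2>0$. Hence $\ell(F)\le k+1$.

If $F$ is Gaussian, integration by parts gives
$$\mathbb E[fw]=\Sigma(\theta\,\mathbb E\partial_zf+\mathbb E\nabla_wf).$$
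By induction, $\mathcal V_j=\mathrm{span}(\Sigma\theta,\dots,\Sigma^j\theta)$. An instrument of order $\ell$ satisfies $1=\mathbb E[fz]=\mathrm{Var}(z\mid w)\,\mathbb E\partial_zf$ and $\mathbb E\nabla_wf\in\mathcal V_{\ell-1}$. So $\theta\in\mathcal V_{\ell-1}$, which forces $\ell-1\ge k$. $\square$

*Proof of Proposition 2.* If (5) holds for all $k$, then $w-az$ is Gaussian and independent of $z$. Dividing characteristic functions shows that $z$ is Gaussian. The converse is immediate.

For the examples, $w$ is a positive multiple of $\zeta$ plus a Gaussian variable independent of $\zeta$. If $z$ is a strictly increasing nonlinear function of $\zeta$, then $\mathbb E[w\mid z]$ is nonlinear and $\ell^*=1$.

For the centered indicator of $\{\zeta>c\}$, equation (5) holds with $k=1$. The two conditional variances of $\zeta$ are $\mathrm{Var}(\zeta\mid\zeta>c)$ and $\mathrm{Var}(\zeta\mid\zeta>-c)$. The first is strictly decreasing in $c$ (Sampford, 1953), so $\ell^*=2$ for $c\ne0$. For $c=0$ the variances agree, but the half-normal law has a nonzero third cumulant, so $\ell^*=3$. $\square$
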